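\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sR}{\mathsf{R}}
\DeclareMathOperator*{\avg}{avg}

\title[Corner-type averages of arbitrary multilinearity]{Corner-type averages of arbitrary multilinearity: characterization of the smoothing curves and applications}
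\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{42B15, 42B20, 42B25}
\keywords{Smoothing inequality, multilinear average, sublevel set estimate, corner-type pattern}

\begin{abstract}
For every $n$, we determine the real analytic curves $\gamma$ in $\R^n$ for which the average
\[
\int \prod_{j=1}^n f_j(x+\gamma_j(t)e_j)\,\rho(t)\,dt
\]
is small whenever some $f_j$ oscillates rapidly in the variable $x_j$. This happens if and only if the functions $\gamma_j'e^{A_j\gamma_j}$ are linearly independent for every $A\in\C^n$, and the gain at frequency $\lambda$ is then $\exp(-(\log\lambda)^c)$. The case $n=2$, with a power gain, is due to Hsu and Lin. From $n=3$ on, complex exponents produce new obstructions; for instance, the helix is not smoothing. The proof rests on a sublevel set estimate with $n$ unknown measurable functions.

The applications are bounds for lacunary maximal operators, a pointwise ergodic theorem for commuting flows, and a gap estimate for curved corners in sets of positive measure, all in arbitrary dimension.
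\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $n\geq2$, let $I$ be a compact interval, and let $\gamma=(\gamma_1,\dots,\gamma_n)$ be real analytic on a neighborhood of $I$. For a weight $\rho$ of bounded variation, the $n$-linear corner-type average is
\begin{equation}\label{eq_A}
\cA_{\gamma,\rho}(f_1,\dots,f_n)(x):=\int_I\prod_{j=1}^n f_j(x+\gamma_j(t)e_j)\,\rho(t)\,dt,\qquad x\in\R^n.
\end{equation}
A factor of $f_j$ that is independent of $x_j$ passes through the integral. Thus only oscillation of $f_j$ in $x_j$ can produce a gain. Fix exponents with
\begin{equation}\label{eq_exponents}
1<p_1,\dots,p_n<\infty,\qquad \frac1p=\frac1{p_1}+\dots+\frac1{p_n}\leq1 .
\end{equation}
Let $\varepsilon_{\gamma,\rho}(\lambda)$ be the best constant in the inequality
\begin{equation}\label{eq_smoothing}
\|\cA_{\gamma,\rho}(f_1,\dots,f_n)\|_{L^p}\leq\varepsilon_{\gamma,\rho}(\lambda)\prod_{j=1}^n\|f_j\|_{L^{p_j}},
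\qquad \widehat{f_m}=0\text{ on }\{|\xi_m|\leq\lambda\}\text{ for some }m .
\end{equation}
We call $\cA_{\gamma,\rho}$ \emph{smoothing} if $\varepsilon_{\gamma,\rho}(\lambda)\to0$ as $\lambda\to\infty$.

For $n=2$, Christ, Durcik, and Roos \cite{CDR} proved smoothing along the parabola, and Hsu and Lin \cite{HL} found all the analytic curves for which it holds. For general $n$, Kosz, Mirek, Peluse, Wan, and Wright \cite{KMPWW} treated polynomials of distinct degrees, following the one-dimensional result of \cite{KMPW}. The method of \cite{HL} is bilinear, and that of \cite{KMPW,KMPWW} depends on polynomial structure. Hsu and Lin ask whether the reach of the two approaches can be combined. Our main theorem characterizes the smoothing analytic curves for every $n$.

\begin{definition}[Resonance]
The curve $\gamma$ is \emph{resonant} if there are $A\in\C^n$ and $c\in\C^n\setminus\{0\}$ such that
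\begin{equation}\label{eq_res}
\sum_{j=1}^n c_j\,\gamma_j'(t)\,e^{A_j\gamma_j(t)}=0,\qquad\forall t\in I.
\end{equation}
\end{definition}

\begin{theorem}\label{thm_main}
Assume \eqref{eq_exponents}.
\begin{enumerate}
\item If $\gamma$ is not resonant, there are $c,C>0$, depending only on $\gamma$ and the exponents, such that
\[
\varepsilon_{\gamma,\rho}(\lambda)\leq C\|\rho\|_{BV}\exp\big(-(\log\lambda)^c\big),\qquad\forall\lambda\geq2.
\]
\item If $\gamma$ is resonant and $\int_I\rho\neq0$, then $\cA_{\gamma,\rho}$ is not smoothing.
\end{enumerate}
\end{theorem}

Here $\|\rho\|_{BV}$ is the sum of the supremum norm and the total variation.

\begin{remark}[The new obstructions]
After integration, \eqref{eq_res} says that $\gamma$ lies in a complex affine hyperplane once some of the coordinates $y_j$ are replaced by $e^{A_jy_j}$. For $n=2$, taking absolute values reduces to real $A$ and $c$, and one recovers the four exceptional classes of \cite[Theorem 1.1]{HL}. A related obstruction was found by Christ and Zhou \cite{CZ}.

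For $n\geq3$, real exponents do not suffice. The helix $(t,\cos t,\sin t)$ has non-vanishing curvature and torsion, yet it is resonant because $e^{i\gamma_1}=\gamma_2+i\gamma_3$. It satisfies no relation \eqref{eq_res} with $A\in\R^3$. Indeed, periodicity forces the first term to be constant, and evaluation at $t=0,\pi$ then gives $c=0$.
\end{remark}

\begin{remark}[The rate]
Our gain is stronger than every power of $\log\lambda$, which is enough for the applications below. It is weaker than the gain $\lambda^{-c}$ obtained in \cite{CDR,HL,KMPWW} for the curves treated there. We do not obtain a power gain for general non-resonant curves with $n\geq3$.
\end{remark}

For algebraic curves, and in particular for polynomials whose degrees may coincide, the criterion simplifies.

\begin{corollary}\label{cor_alg}
Let $\gamma_1,\dots,\gamma_n$ be algebraic functions and $\int_I\rho\neq0$. Then $\cA_{\gamma,\rho}$ is smoothing if and only if $\gamma$ is not contained in an affine hyperplane.
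\end{corollary}

\subsection{The sublevel set estimate}
We prove Theorem \ref{thm_main} by induction on $n$, together with the following statement.

\begin{theorem}\label{thm_sublevel}
If $\gamma$ is not resonant, there are $c,C>0$ such that, for all measurable $v_j:\R^n\to\R$ and all $K\geq2$, the set of $(x,t)\in[0,1]^n\times I$ satisfying
\[
\Big|\sum_{j=1}^n\gamma_j'(t)\,v_j(x+\gamma_j(t)e_j)\Big|\leq1,\qquad
\max_j|v_j(x+\gamma_j(t)e_j)|\geq K
\]
has measure at most $C\exp(-(\log K)^c)$.
\end{theorem}

The reduction of a smoothing inequality to a sublevel set estimate for local frequencies is due to Christ \cite{Ch1} and to Christ, Durcik, and Roos \cite{CDR}. Christ carried it out for four functions of one variable in \cite{Ch2}, using the three-term estimate of \cite{Ch3}. The idea of differentiating an approximate solution at a small scale also appears in \cite{Ch3}. We further use the replacement of a function by its dual function, as in Peluse and Prendiville \cite{PP}.

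If the functions $v_j$ were smooth and the sum vanished, repeated differentiation and the Nullstellensatz would give $v_j=0$. The difficulty is that the $v_j$ are only measurable and the equation holds on a small set. The lower-order estimates show that differences of $v_j$ are nearly constant at small scales. By a theorem of Sanders \cite{San}, a large part of the graph of $v_j$ then lies in a generalized arithmetic progression of low rank. We find a range of scales on which this progression has a slope, and that slope serves as a derivative. Slopes found at different scales need not agree. Their difference, however, solves a more overdetermined system, and this can happen only a bounded number of times.

\subsection{Applications}
In the three statements below, $\gamma$ is not resonant.

\textit{Maximal Operator.} Hsu and Lin \cite{HL} bounded the bilinear lacunary maximal operator along analytic curves. Multilinear maximal and singular integral operators along monomial curves were studied in \cite{BK,DFR,GLZ}, on the basis of \cite{KMPWW}. We obtain the following estimate, in which the endpoint $p=1$ is included.

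\begin{theorem}\label{thm_max}
Assume \eqref{eq_exponents} and $p_j\geq2$ for all $j$. Then
\[
\Big\|\sup_{k\in\Z}|\cA_{2^k\gamma,\rho}(f_1,\dots,f_n)|\Big\|_{L^p}\lesssim\prod_{j=1}^n\|f_j\|_{L^{p_j}}.
\]
\end{theorem}

\textit{Ergodic Averages.} Christ, Durcik, Kova\v{c}, and Roos \cite{CDKR} used smoothing along the parabola to prove pointwise convergence for two commuting flows. Their approach now applies to dilates of $\gamma$.

\begin{theorem}\label{thm_erg}
Let $T_1,\dots,T_n$ be commuting, jointly measurable, measure-preserving flows on a probability space $Y$. Let $f_j\in L^\infty(Y)$, and let $f_j^*$ be the projection of $f_j$ onto the $T_j$-invariant functions. Then
\[
\frac1{|I|}\int_I\prod_{j=1}^nf_j\big(T_j^{s\gamma_j(t)}y\big)\,dt\longrightarrow\prod_{j=1}^nf_j^*(y)
\]
in $L^1(Y)$ as $s\to\infty$, and almost everywhere along every sequence $s_k\geq\exp(k^\epsilon)$ with $\epsilon>0$.
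\end{theorem}

\textit{Corner-Type Pattern.} Gap estimates for nonlinear patterns in sets of positive measure begin with Bourgain \cite{Bou}. Parabolic corners were treated in \cite{CDR}, and Hsu and Lin \cite{HL} proved a doubly exponential bound for non-resonant analytic curves in the plane. A bound of the same form holds in every dimension.

\begin{theorem}\label{thm_pattern}
Suppose that $0$ is the left endpoint of $I$ and $\gamma(0)=0$. There is $C=C_\gamma$ such that every set $E\subseteq[0,1]^n$ of positive measure contains points
\[
x,\quad x+\gamma_1(t)e_1,\quad\dots,\quad x+\gamma_n(t)e_n
\]
with $t\in I$ and $t>\exp(-\exp(C|E|^{-C}))$.
\end{theorem}

\section{Smoothing and sublevel set estimates on the torus}

Let $\T=\R/\Z$ and $X=\T^n\times I$, and normalize $|I|=1$. For $w=(x,t)\in X$ and $g\in\R^n$, write
\[
z_0(w):=x,\qquad z_j(w):=x+\gamma_j(t)e_j,\qquad w+g:=(x+g,t).
\]
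We abbreviate $z_j(w)$ to $z_j$ and put $e(y):=e^{2\pi iy}$ and $[n]:=\{1,\dots,n\}$. For a tuple $v=(v_1,\dots,v_n)$ of scalar or vector valued functions on $\T^n$, set
\[
\cL v(w):=\sum_{j=1}^n\gamma_j'(t)v_j(z_j),\qquad \Delta_gv:=v(\cdot+g)-v.
\]
Let $\E_j^r$ denote the average over the dyadic segments of length $r$ parallel to $e_j$. The symbol $\sQ(\delta)$ stands for $\exp(C\log^C(2/\delta))$. Constants may change from line to line, and may depend on $\gamma$ and on the number of components of the functions involved.

For $J\subseteq\{0,\dots,n\}$ and an interval $I'\subseteq I$, consider
\[
\Lambda_{J,I'}(f):=\int_{\T^n\times I'}\prod_{j\in J}f_j(z_j)\,dw.
\]
We name two assertions, each to hold with some $c,C>0$.
\begin{itemize}
\item[$\sS(J)$:] For all $I'$, all $|f_j|\leq1$, all $m\in J\setminus\{0\}$, and all dyadic $r<1$, replacing $f_m$ by $\E_m^rf_m$ changes $\Lambda_{J,I'}(f)$ by at most $C\exp(-(\log\frac1r)^c)$.
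\item[$\sR(J)$:] Here $J\subseteq[n]$. For all measurable real $v_j$ and all $K\geq2$,
\[
\Big|\Big\{w:\Big|\sum_{j\in J}\gamma_j'(t)v_j(z_j)\Big|\leq1,\ \max_{j\in J}|v_j(z_j)|\geq K\Big\}\Big|\leq C\exp(-(\log K)^c).
\]
\end{itemize}

\begin{theorem}\label{thm_torus}
If $\gamma$ is not resonant, then $\sS([n])$, $\sR([n])$, and $\sS(\{0,\dots,n\})$ hold.
\end{theorem}

For $J=\{j\}\subseteq[n]$, the assertion $\sS(J)$ is trivial and $\sR(J)$ follows from Lemma \ref{lem_remez}. Non-resonance passes to $(\gamma_j)_{j\in J}$, and the variables $x_i$ with $i\notin J$ act as parameters. By induction, \emph{we assume throughout Sections 2 and 3 that $\gamma$ is not resonant and that $\sS(J)$ and $\sR(J)$ hold for all nonempty $J\subsetneq[n]$.}

We argue by contradiction, along sequences of counterexamples. All objects depend on a suppressed index, except $\gamma$ and those called fixed. One of these objects is a parameter $L\to\infty$.

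\begin{definition}[Orders of magnitude]
A quantity is \emph{moderate} if it is $O(\exp(L^C))$ for some fixed $C$. It is \emph{negligible} if it is $O(\exp(-L^C))$ for every fixed $C$. It is \emph{substantial} if its reciprocal is moderate, and \emph{huge} if its reciprocal is negligible. We write $a\approx b$ if $a-b$ is negligible. A set is substantial if its measure is.
\end{definition}

Bounds said to hold on a set are uniform on that set. The letter $M\geq1$ denotes a moderate quantity, which may change from line to line. We pass to subsequences without comment, so that every quantity is either negligible or substantial. By considering the median, every function on a substantial set is either negligible or substantial on some substantial subset. A statement proved for every sequence of parameters holds uniformly in the parameter, as one sees by choosing a nearly worst value for each index.

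Non-resonance with $A=0$ implies that none of the functions $\gamma_i'$ and $(\gamma_j'/\gamma_i')'$, $i\neq j$, vanishes identically. After removing a set of measure $\delta/10$ from $I$, we are left with $O(1)$ intervals on which all of them have size $\gtrsim\delta^C$. We write $I_1$ for an interval on which all of them are substantial.

\begin{definition}[Flatness]
Partition $\T^n$ into dyadic cubes of side $r$, or into dyadic segments or squares of side $r$ parallel to given axes. We say that $v_j$ is \emph{$\beta$-flat on $E\subseteq X$ along the partition} if there is a function $\phi$, constant on cells, with $|v_j(z_j)-\phi(z_j)|\leq\beta$ on $E$. The tuple $v$ is \emph{$(r,\beta)$-flat} on $E$ if every $v_j$ is $\beta$-flat on $E$ along the cubes of side $r$.
\end{definition}

\begin{definition}[Approximate solutions and their fields]
An \emph{approximate solution} consists of a tuple $u$ of real measurable functions bounded by $O(1)$, a substantial set $E\subseteq\T^n\times I_1$, and a negligible $\eta>0$ with $\log(1/\eta)$ moderate, such that $|\cL u|\leq\eta$ on $E$. It is \emph{nontrivial} if $\max_j|u_j(z_j)|\geq1/2$ on $E$.

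A \emph{scalar field} on a substantial set $E'$ is a tuple
\begin{equation}\label{eq_field}
v=\sum_{l=1}^kc_l\,u(\cdot+g_l),\qquad k\text{ fixed},\quad c_l\in\R,\quad E'+g_l\subseteq E,
\end{equation}
such that $\eta_v:=\eta\sum_l|c_l|$ is negligible and every $v_j(z_j)$ is moderate on $E'$. A \emph{field} is a vector of a fixed number of scalar fields; in this case $\eta_v$ is the maximum over the components. Note that each component of $\cL v$ is at most $\eta_v$ in absolute value on $E'$.
\end{definition}

\begin{definition}[Regularity]
An approximate solution is \emph{regular} if there is a fixed $C_0\geq2$ with the following property. Let $v$ be a field on $E'$, let $T$ be huge with $T\eta_v$ negligible, and let $r$ be dyadic with $\log(1/r)\geq(\log T)^{C_0}$. Then $v$ is $(r,M/T)$-flat on a substantial subset of $E'$.
\end{definition}

\begin{proposition}[Local frequencies]\label{prop_freq}
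Let $J=[n]$, or let $J=\{0,\dots,n\}$ and assume $\sS([n])$. If $\sS(J)$ fails, there is a nontrivial approximate solution. If $J=[n]$, there are moreover functions $|B_j|\leq1$ such that
\begin{equation}\label{eq_decor}
\Big|\int e(\sigma u_1(z_1))\prod_{j=2}^nB_j(z_j,\sigma)\,d\mu(\sigma)\Big|\quad\text{is substantial on }E,
\end{equation}
where $\mu$ is the convolution of the uniform probability measure on $[-\eta^{-2},\eta^{-2}]$ with itself.
\end{proposition}

\begin{proposition}[Regularity]\label{prop_reg}
An approximate solution is regular if it satisfies \eqref{eq_decor}. If $\sS([n])$ holds, every approximate solution is regular.
\end{proposition}

\begin{proposition}[Rigidity]\label{prop_rigid}
No regular approximate solution is nontrivial.
\end{proposition}

We first deduce Theorem \ref{thm_torus} from these propositions. Proposition \ref{prop_rigid} is proved in Section \ref{sec_rigid}.

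\subsection{Proof of Theorem \ref{thm_torus}}
The three propositions immediately give $\sS([n])$.

To prove $\sR([n])$, it suffices, after summing over dyadic ranges and decreasing $c$, to bound the set where $|\cL v|\leq1$ and $K\leq\max_j|v_j(z_j)|\leq2K$. If no bound of the required form holds, there is a sequence with $K\to\infty$ for which this set has measure at least $e^{-L}$, where $L=(\log K)^{o(1)}$. We may assume $L\geq\log\log K$. Put $u_j=K^{-1}v_j\1_{|v_j|\leq2K}$ and $\eta=1/K$, and restrict to a suitable interval $I_1$. This is a nontrivial approximate solution. It is regular by $\sS([n])$ and Proposition \ref{prop_reg}, which contradicts Proposition \ref{prop_rigid}.

With $\sS([n])$ known, the three propositions also give $\sS(\{0,\dots,n\})$. \qed

\subsection{Proof of Proposition \ref{prop_freq}: local frequencies}

\subsubsection{Reduction to one frequency scale}
Fix an even smooth $\varphi$ with $\1_{[-1,1]}\leq\varphi\leq\1_{[-2,2]}$. Let $P_\lambda$ act on $f_j$, $j\geq1$, through the multiplier $\varphi(\xi_j/\lambda)$, and leave $f_0$ unchanged. Suppose that
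\begin{equation}\label{eq_dyadic}
|\Lambda_{J,I'}(f)|\leq C\exp(-(\log\lambda)^c)
\end{equation}
whenever $|f_j|\leq1$, every $f_j$ with $j\geq1$ has spectrum in $|\xi_j|\leq4\lambda$, and some $f_m$ has spectrum in $|\xi_m|\geq\lambda$. Telescoping over the scales $2^k\lambda$ gives a bound of the same form for $\Lambda_{J,I'}(f)-\Lambda_{J,I'}(P_\lambda f)$, now for arbitrary $|f_j|\leq1$. Since $\|P_\lambda(f_m-\E_m^rf_m)\|_\infty\lesssim r\lambda$, the choice $\lambda=r^{-1/2}$ yields $\sS(J)$.

Hence \eqref{eq_dyadic} fails. We obtain a sequence of such functions with $\lambda\to\infty$ and
\[
|\Lambda_{J,I'}(f)|\geq e^{-L},\qquad \log\log\lambda\leq L=(\log\lambda)^{o(1)}.
\]
Choose $I_1\subseteq I'$ such that $\Lambda(f):=\Lambda_{J,I_1}(f)$ is substantial. Choose a huge $K$ with $\log K=(\log\lambda)^{o(1)}$ such that $r:=K/\lambda$ is dyadic.

A \emph{wave} in direction $j$ is a function that has the form $b\,e(\xi x_j)$, with $|b|\leq1$ and $\xi\in\R$, on each dyadic segment of length $r$ parallel to $e_j$. The numbers $b$ and $\xi$ depend measurably on the segment.

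\subsubsection{Correlation with waves}
We claim the following. Suppose that $f$ is any tuple bounded by $O(1)$ for which $\Lambda(f)$ is substantial and
\begin{equation}\label{eq_lip}
\|f_l(\cdot+se_l)-f_l\|_{L^1}\lesssim\lambda|s|,\qquad l\in[n],\ s\in\R.
\end{equation}
Then each $f_j$, $j\in[n]$, has a substantial inner product with a wave in direction $j$.

If $0\in J$, put $i=0$, $e_0=0$, $w^\sigma=(x,t+\sigma)$, and $\kappa_l=\gamma_l'$. Otherwise choose $i\in[n]\setminus\{j\}$ and put
\begin{equation}\label{eq_flow}
w^\sigma=(x-\sigma e_i,t^\sigma),\qquad\gamma_i(t^\sigma)=\gamma_i(t)+\sigma,\qquad\kappa_l=\gamma_l'/\gamma_i'.
\end{equation}
In both cases this flow preserves $z_i$. For $|\sigma|\leq2r$, it preserves the measure on $\T^n\times I_1$ up to a negligible error. Let $F=\prod_{l\in J\setminus\{i\}}f_l(z_l)$. Averaging along the flow and applying Cauchy--Schwarz, we find that $\int F(w)\overline{F(w^\sigma)}\,dw$ is substantial for a substantial proportion of $\sigma\in[-2r,2r]$.

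Cut $I_1$ into intervals of length about $K^{-2}$. If $t$ and $t_0$ lie in the same one, then
\[
z_l(w^\sigma)=z_l(w)-\sigma e_i+\big(\sigma\kappa_l(t_0)+O(MrK^{-2})\big)e_l .
\]
The error occurs only in the direction $e_l$, so it is harmless by \eqref{eq_lip}. We apply $\sS(J\setminus\{i\})$ on each short interval to the functions $f_l\,\overline{f_l}(\cdot-\sigma e_i+\sigma\kappa_l(t_0)e_l)$. Since $K^2\exp(-(\log\frac1r)^c)$ is negligible, the norm
\[
\big\|\E_j^r\big(f_j\,\overline{f_j}(\cdot-\sigma e_i+\sigma\kappa_j(t_0)e_j)\big)\big\|_{L^1}
\]
is substantial for a substantial proportion of $(\sigma,t_0)$.

If $i\neq0$, fix $\sigma$ with $|\sigma|/r$ substantial and vary $t_0$. If $i=0$, fix $t_0$ and vary $\sigma$. In either case we find a single bounded function $h$ such that $\|\E_j^r(f_j\,h(\cdot+se_j))\|_{L^2}$ is substantial for a substantial proportion of $s\in[-Mr,Mr]$. On each dyadic segment $Q$, Plancherel's theorem gives
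\[
\int_{|s|\leq Mr}\Big|\int_Qf_j(y)h(y+s)\,dy\Big|^2ds\lesssim Mr\,\sup_\xi\Big|\int_Qf_j(y)e(-\xi y)\,dy\Big|^2 .
\]
Choosing a nearly optimal $\xi$ on each segment proves the claim.

\subsubsection{Replacement by waves}
We replace $f_1,\dots,f_n$ in turn by waves with frequencies at most $8\lambda$. Such waves satisfy \eqref{eq_lip}.

At step $j$, write $\Lambda(f)=\int f_jD$ with $D$ bounded. Let $\Pi$ have a smooth even multiplier $0\leq\psi(\xi_j/\lambda)\leq1$ that equals $1$ on the spectrum of $f_j$ and vanishes for $|\xi_j|\geq8\lambda$. If $j=m$, let it also vanish for $|\xi_j|\leq\lambda/2$. By Cauchy--Schwarz, $\|\Pi D\|_2^2=\int(\Pi^2\overline D)D$ is substantial. The claim, applied with $\Pi^2\overline D$ in place of $f_j$, gives a wave $\chi$ such that $\int(\Pi^2\chi)D$ is substantial. Up to an error $O(1/K)$ in $L^1$, which comes from the ends of the segments, $\Pi^2\chi$ is the wave obtained by multiplying each coefficient $b$ by $\psi(\xi/\lambda)^2$. We take this wave as the new $f_j$, with frequency $0$ where the coefficient vanishes.

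\subsubsection{The equation for the frequencies}
Let $\xi_j(z)$ be the frequency of the wave $f_j$ at $z$. Put $u_j=\xi_j/\lambda$, $\eta=K^{-1/4}$, and $r'=r/\sqrt K$. On $\T^n\times\R$, let $\Phi=\1_{I_1}(t)\prod_{j\in J}f_j(z_j)$. Let $N_0$ and $N_1$ be the averages over translations by at most $r'$ in $t$ and in $x_1$, respectively. These operators are self-adjoint and commute. Therefore
\[
\int N_0^2\Phi\cdot\overline{N_1^2\Phi}=\|N_0N_1\Phi\|_2^2\gtrsim|\Lambda(f)|^2 .
\]
Hence $N_0^2\Phi$ and $N_1^2\Phi$ are both substantial on a substantial set $E$. Remove the negligible part where $t$ is within $Cr'$ of an endpoint of $I_1$, or where some $z_j$ is within $Cr'$ of an end of its segment. On what remains,
\begin{align*}
N_0^2\Phi(w)&=\Phi(w)\Big(\avg_{|\sigma|\leq r'}e\big(\sigma\lambda\cL u(w)\big)\Big)^2+O(\lambda r'^2),\\
|N_1^2\Phi(w)|&\leq\Big|\int e(\sigma u_1(z_1))\prod_{j\in J\setminus\{1\}}f_j(z_j+\sigma\lambda^{-1}e_1)\,d\mu(\sigma)\Big|.
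\end{align*}
The first line gives $|\cL u|\leq M/\sqrt K\leq\eta$. It also gives $\Phi\neq0$, so that $|u_m(z_m)|\geq1/2$. When $J=[n]$, the second line gives \eqref{eq_decor}. \qed

\subsection{Three lemmas on flatness}
We will often use the following consequence of Cauchy--Schwarz. If a set of measure $\delta$ is cut into $N$ cells, the pairs of its points lying in a common cell have measure at least $\delta^2/N$.

Given $E\subseteq X$ and $j$, call $z\in\T^n$ \emph{popular} if the set $\{t:(z-\gamma_j(t)e_j,t)\in E\}$ has measure at least $|E|/2$. At least half of $E$ lies over popular points.

\begin{lemma}\label{lem_pairs}
Suppose that a proportion $\delta'$ of the pairs $(z,z')$ lying in a common cell have $z$ popular and $|v_j(z)-v_j(z')|\leq\beta$. Then $v_j$ is $\beta$-flat along the partition on a subset of $E$ of measure at least $\delta'|E|/2$.
\end{lemma}
\begin{proof}
By averaging, fix the position of $z'$ within its cell so that the hypothesis holds for a set of $z$ of measure at least $\delta'$. Pull this set back to $E$.
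\end{proof}

\begin{lemma}[From segments to cubes]\label{lem_cubes}
Let $|E|\geq\delta$ and $|\cL v|\leq\beta$ on $E$. Suppose that every $v_j$ is $\beta$-flat on $E$ along the segments of length $r$ parallel to $e_j$. Then $v$ is $(r,\sQ(\delta)\beta)$-flat on a subset of $E$ of measure $\gtrsim\delta^C$.
\end{lemma}
\begin{proof}
Fix $i\neq j$ and keep only the $w\in E$ with $z_j$ popular. Consider the pairs $(w,s)$ with $|s|\leq r$ and $w,w+se_i\in E$ such that neither $z_i$ nor $z_j$ leaves its dyadic segment parallel to $e_i$. They form a proportion $\gtrsim\delta^2$. For these pairs $|\Delta_{se_i}v_i(z_i)|\leq2\beta$, and hence
\[
\Big|\sum_{l\neq i}\gamma_l'(t)\Delta_{se_i}v_l(z_l)\Big|\lesssim\beta .
\]
By $\sR([n]\setminus\{i\})$, applied for each $s$, at least half of them satisfy $|\Delta_{se_i}v_j(z_j)|\leq\sQ(\delta)\beta$. Apply Lemma \ref{lem_pairs}, and repeat for all $i\neq j$. We obtain a set of measure $\gtrsim\delta^C$ on which every $v_j$ is $\sQ(\delta)\beta$-flat along each of the $n$ families of segments.

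Let $G$ be the set of popular points of this set for the index $j$. Two random points of a common dyadic cube span an axis-parallel box. By $n$ applications of Cauchy--Schwarz, all its vertices lie in $G$ with probability at least $|G|^{2^n}$. In that event, the values of $v_j$ at the two points differ by at most $2n\sQ(\delta)\beta$. Apply Lemma \ref{lem_pairs} for each $j$ in turn.
\end{proof}

The next lemma says that the oscillation of a solution cannot jump as the scale increases. It is important that the measure in its conclusion does not depend on $B$ or $K$.

\begin{lemma}[Absence of jumps]\label{lem_jump}
Let $r\leq s=Kr\leq1$ be dyadic. Let $|E|\geq\delta$, and suppose that $|\cL v|\leq\beta$ and $s\max_j|v_j(z_j)|\leq\beta$ on $E$. Suppose that, for each $j$ and each dyadic cube $Q$ of side $r$, the values $v_j(z_j)$ with $w\in E$ and $z_j\in Q$ are covered by $B$ balls of radius $\beta$. Then $v$ is $\big(s,\sQ(\frac\delta{BK})\beta\big)$-flat on a subset of $E$ of measure $\gtrsim\delta^C$.
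\end{lemma}
\begin{proof}
Restrict $t$ to an interval on which all $\gamma_i'$ and $(\gamma_j'/\gamma_i')'$, $i\neq j$, have size $\gtrsim\delta^C$. Fix $j$, keep only the $w$ with $z_j$ popular, and choose $i\neq j$. We use the flow \eqref{eq_flow}. Each fiber of $z_i$ splits into $O(1/s)$ arcs, on each of which $z_j$ stays in one dyadic square of side $s$ parallel to $e_i$ and $e_j$. Hence a proportion $\gtrsim\delta^C$ of the pairs $(w,\sigma)\in X\times[-s,s]$ have $w$ and $w^\sigma$ in $E$ and in the same arc. We may also require $|\sigma|\gtrsim\delta^Cs$. Since $z_i(w^\sigma)=z_i(w)$ and $|t^\sigma-t|\lesssim\delta^{-C}s$, these pairs satisfy
\begin{equation}\label{eq_short}
\Big|\sum_{l\neq i}\gamma_l'(t)\big(v_l(z_l(w))-v_l(z_l(w^\sigma))\big)\Big|\lesssim\delta^{-C}\beta .
\end{equation}
We also have
\begin{equation}\label{eq_jac}
\partial_t\big(\gamma_l(t^\sigma)-\gamma_l(t)\big)=\gamma_i'(t)\big(\kappa_l(t^\sigma)-\kappa_l(t)\big).
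\end{equation}

Fix $\sigma$ and a $t$-interval of length $c\delta^C/K$. By \eqref{eq_jac}, the vector $z_l(w^\sigma)-z_l(w)$ stays within $r$ of a constant there. Thus the $l$-th difference in \eqref{eq_short} is within $2\beta$ of one of $O(B^2)$ functions of $z_l(w)$ alone. Apply $\sR([n]\setminus\{i\})$ to every choice of these functions on every such interval. The pairs for which some difference in \eqref{eq_short} exceeds $C\delta^{-C}K'\beta$ form a proportion at most
\[
C\delta^{-C}KB^{2n}\exp(-(\log K')^c).
\]
With $K'=\sQ(\frac\delta{BK})$, we can discard them and keep half of our pairs.

For $l=j$, the expression \eqref{eq_jac} has constant sign in $t$ and size $\gtrsim\delta^Cs$. So the remaining pairs $(z_j(w),z_j(w^\sigma))$ form a proportion $\gtrsim\delta^C$ of the pairs in a common square. By Lemma \ref{lem_pairs}, $v_j$ is flat along these squares on a subset of measure $\gtrsim\delta^C$. In particular it is flat along the segments parallel to $e_j$. Repeat for each $j$ and apply Lemma \ref{lem_cubes}.
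\end{proof}

\subsection{Proof of Proposition \ref{prop_reg}: regularity}
We may treat one component at a time, so let $v$ be a scalar field \eqref{eq_field} on $E'$. We first find a set $J$ for which $\sS(J)$ is known, coefficients $a_j$, and functions $|\widetilde B_j|\leq1$ such that
\begin{equation}\label{eq_decor2}
\Big|\avg_{|\tau|\leq T}\prod_{j\in J}\widetilde B_j(z_j,\tau)\,e\big(\tau a_j(t)v_j(z_j)\big)\Big|
\end{equation}
is substantial on a substantial set $E''\subseteq E'$. If $\sS([n])$ holds, take $J=[n]$, $a_j=\gamma_j'$, and $\widetilde B_j=1$.

Otherwise assume \eqref{eq_decor}. For $w\in E'$, multiply the integrals \eqref{eq_decor} at the points $w+g_1,\dots,w+g_k$, with integration variables $\sigma_1,\dots,\sigma_k$. The product is substantial. For $|\tau|\leq T$, the shifts $\sigma_l\mapsto\sigma_l+c_l\tau$ change it negligibly, because $T\eta_v$ is negligible. Average over $\tau$, and then fix $\sigma_1,\dots,\sigma_k$ by the pigeonhole principle. Put
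\[
J=\{2,\dots,n\},\qquad a_j=-\gamma_j'/\gamma_1',\qquad\widetilde B_j(z,\tau)=\prod_lB_j(z+g_l,\sigma_l+c_l\tau).
\]
Since $\tau v_1(z_1)\approx\sum_{j\geq2}\tau a_j(t)v_j(z_j)$ on $E'$, we obtain \eqref{eq_decor2}.

Redefine each $v_j$ to be zero where it exceeds its moderate bound; this changes nothing on $E'$. Fix $j\in J$, and let $G$ be the set of popular points of $E''$. Multiply the square of \eqref{eq_decor2} by $\1_G(z_j)$ and integrate over all of $\T^n\times I_1$. The result is substantial. Expand the square, cut $I_1$ into intervals of length about $T^{-2}$, and on each of them replace $a_l(t)$ by $a_l(t_0)$. This costs $O(M/T)$. Now apply $\sS(J)$. If $C_0$ is large enough, the error $T^2\exp(-(\log\frac1r)^c)$ is negligible. Hence
\[
\big\|\E_j^r\big(\1_G\,\widetilde B_j(\cdot,\tau)\overline{\widetilde B_j(\cdot,\tau')}\,e((\tau-\tau')a_j(t_0)v_j)\big)\big\|_{L^2}
\]
is substantial for a substantial proportion of $(\tau,\tau',t_0)$.

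In the first case, fix $\tau',t_0$ and vary $\tau$. In the second, fix $\tau,\tau'$ with $|\tau-\tau'|/T$ substantial and vary $t_0$. We obtain a single function $|b|\leq\1_G$ such that $\|\E_j^r(b\,e(\vartheta v_j))\|_2^2$ is substantial for a substantial proportion of $\vartheta\in[-MT,MT]$. Integrate against $\phi(\vartheta/(MT))$, where $\phi\geq\1_{[-1,1]}$ is a Schwartz function with $\widehat\phi$ supported in $[-1,1]$. It follows that a substantial proportion of the pairs $z,z'$ in a common segment satisfy $z\in G$ and $|v_j(z)-v_j(z')|\leq1/T$. By Lemma \ref{lem_pairs}, $v_j$ is $1/T$-flat along the segments parallel to $e_j$ on a substantial subset of $E''$. Repeat for every $j\in J$.

In the second case it remains to treat $v_1$. Take pairs $(x,t),(x,t')$ in the set just obtained such that $|t-t'|\leq r$, the point $z_1$ is popular, and each $z_j$ stays in its dyadic segment parallel to $e_j$. They form a substantial proportion of the triples $(x,t,t')$ with $|t-t'|\leq r$. The bound $|\cL v|\leq\eta_v$ and the flatness of $v_2,\dots,v_n$ show that the two values of $v_1$ differ by at most $M/T$. Since $\gamma_1'$ is substantial, Lemma \ref{lem_pairs} applies to $v_1$ as well. Lemma \ref{lem_cubes} completes the proof. \qed

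\section{Rigidity of approximate solutions}\label{sec_rigid}

Fix a regular approximate solution. A \emph{relation} for a field $U$ is a statement $\sum_jA_j(t)U_j(z_j)\approx0$, where the $A_j$ are fixed analytic row vectors. The next proposition allows us to differentiate relations. The case $\theta=0$ describes a gradient so large that the variation of the coefficients is invisible after normalization.

\begin{proposition}[Differentiation]\label{prop_diff}
Let $U$ be a field on $E'$ satisfying a finite list of relations. There are $\theta\in\{0,1\}$, a substantial set $E''\subseteq E'$, and fields $U^1,\dots,U^n$ on $E''$ such that, for each relation in the list,
\begin{equation}\label{eq_diff}
\sum_jA_jU_j^a(z_j)\approx0\quad(a\in[n]),\qquad
\sum_j\big(\gamma_j'A_jU_j^j(z_j)+\theta A_j'U_j(z_j)\big)\approx0
\end{equation}
on $E''$. If $\theta=0$, then $\max_{a,j}|U_j^a(z_j)|$ is substantial on $E''$.
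\end{proposition}

The second ingredient is algebraic. It is the only place where this induction step uses \eqref{eq_res} with $A\neq0$. Define polynomials in $\xi\in\C^n$ by
\[
W_{lj}(t,\xi):=\big(\partial_t+\gamma_j'(t)\xi_j\big)^l\gamma_j'(t),\qquad l\geq0,\ j\in[n].
\]

\begin{proposition}[A left inverse]\label{prop_cert}
There are an analytic function $D\not\equiv0$ on $I$ and finitely many polynomials $Q_{il}(t,\xi)$ in $\xi$, with real analytic coefficients, such that $\sum_lQ_{il}W_{lj}=D\delta_{ij}$ for all $i,j\in[n]$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop_rigid}}
For $H=(h,\sigma)\in\R^n\times\R$, let $\pi_j(t)H:=h+\sigma\gamma_j'(t)e_j$. This is the differential of $z_j$. A \emph{solution of order $N\geq0$} is a field $V$, with values in the $N$-linear forms on $\R^n$, satisfying the relations
\begin{equation}\label{eq_order}
\sum_j\gamma_j'(t)\,V_j(z_j)\big[\pi_j(t)H_1,\dots,\pi_j(t)H_N\big]\approx0
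\end{equation}
for all coordinate vectors $H_1,\dots,H_N$, and hence for all bounded ones. We call it \emph{nonzero} if $\max_j|V_j(z_j)|$ is substantial on its set. Taking vectors with $\sigma=0$ shows that every scalar component $v$ of $V$ satisfies $\cL v\approx0$.

Suppose, for a contradiction, that $u$ is nontrivial. Then $u$ is a nonzero solution of order $0$.

\subsubsection{The order is bounded}
Fix $j$ and let $N\geq n-1$. For each $i\neq j$, insert $H=(-\gamma_i'(t)e_i,1)$ into one slot of \eqref{eq_order}, using different slots for different $i$. This annihilates the $i$-th term. Therefore $V_j(z_j)$ is negligible on every tensor that has the vectors
\[
\gamma_j'(t)e_j-\gamma_i'(t)e_i,\qquad i\neq j,
\]
in $n-1$ distinct slots and coordinate vectors in the others. At a popular point $z_j$, this holds for a substantial set of $t$. By Lemma \ref{lem_remez}, it then holds for all $t\in I$.

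Consider the polynomials $\prod_{i\neq j}(\gamma_j'(t)\xi_j-\gamma_i'(t)\xi_i)$, $t\in I$. At a common zero $\xi\in\C^n$, one factor vanishes identically in $t$. Since $\gamma_i'$ and $\gamma_j'$ are linearly independent, $\xi_j=0$. By the Nullstellensatz, these polynomials generate an ideal containing $\xi_j^k$ for some $k$, which we take independent of $j$. The span of the tensors above is invariant under permutations of the slots. By symmetrizing in $k$ slots, we see that it contains every product of coordinate vectors in which $e_j$ occurs at least $k$ times.

Let $N\geq nk$. In each product of $N$ coordinate vectors, some $e_j$ occurs at least $k$ times. So, on a substantial subset, each scalar component $v$ of $V$ has $v_j(z_j)\approx0$ for some $j$. By $\sR([n]\setminus\{j\})$, the other entries of $v$ cannot be substantial on a substantial subset. Hence there is no nonzero solution of order $N\geq nk$.

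\subsubsection{Derivatives exist and are unique}
Let $N$ be the largest order for which a nonzero solution $V$ exists along some subsequence. If $U$ is a solution of order $N$, call $(U^a)_{a\in[n]}$ a \emph{derivative} of $U$ if \eqref{eq_diff} holds with $\theta=1$ for all the relations \eqref{eq_order}. Each $U^a$ is then a solution of order $N$.

The equations \eqref{eq_diff} with $\theta=0$ say exactly that $(U^a)_a$ is a solution of order $N+1$. The maximality of $N$ therefore has two consequences.
\begin{enumerate}
\item When Proposition \ref{prop_diff} is applied to a vector of solutions of order $N$, with their relations \eqref{eq_order} in the list, it gives $\theta=1$.
\item Two derivatives of the same solution, defined on the same set, agree up to a negligible error on a substantial subset. Indeed, their difference is a solution of order $N+1$.
\end{enumerate}

We construct solutions $V^\alpha$ of order $N$, indexed by words $\alpha$ in the alphabet $[n]$, such that $V^\varnothing=V$ and $(V^{\alpha a})_a$ is a derivative of $V^\alpha$. Suppose that this has been done for words of length at most $q$. Apply Proposition \ref{prop_diff} to the vector of all these fields, with all the relations obtained so far. By (1), $\theta=1$. By (2), the new derivative of $V^\alpha$ agrees with the old one when $|\alpha|<q$. For $|\alpha|=q$, it defines $V^{\alpha a}$. Consequently, any finite list of relations among the $V^\alpha$ may be differentiated formally in $x$ and $t$ any fixed number of times, at the cost of passing to a substantial subset.

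Differentiate with respect to $x_b$ the relations which say that $(V^{\alpha a})_a$ is a derivative of $V^\alpha$. We find that $(V^{\alpha ab})_a$ is a derivative of $V^{\alpha b}$. By (2), $V_j^{\alpha ab}(z_j)\approx V_j^{\alpha ba}(z_j)$. These are again relations, and they can be differentiated further. Thus $V^\alpha$ is independent of the order of the letters of $\alpha$, up to negligible errors.

\subsubsection{Conclusion}
Let $v$ be a scalar component of $V$. Let polynomials in $\xi$ act by $\xi^\alpha v_j:=v_j^\alpha(z_j)$. Differentiating $\cL v\approx0$ first $l$ times in $t$ and then in $x$ gives
\[
\sum_j\xi^\alpha W_{lj}(t,\xi)\,v_j\approx0 .
\]
By Proposition \ref{prop_cert}, finitely many of these relations imply $D(t)v_i(z_i)\approx0$ for every $i$. This holds for all components on one substantial set. Since $D$ is substantial on most of that set, $V$ is negligible there. This contradicts the choice of $V$. \qed

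\subsection{Proof of Proposition \ref{prop_cert}: the left inverse}
For $A\in\C^n$ we have $W_{lj}(t,A)=e^{-A_j\gamma_j}\partial_t^l(\gamma_j'e^{A_j\gamma_j})$. By analyticity and non-resonance, the infinite matrix $(W_{lj}(t,A))_{l,j}$ has rank $n$ for every $t$ and $A$. For fixed $t$, its $n\times n$ minors therefore have no common zero, so finitely many of them generate the unit ideal. Cramer's rule gives a left inverse with polynomial entries, which we may take real.

One bound on the degrees and on the number of rows works for infinitely many $t$. With this bound, the existence of a left inverse is a finite linear system whose coefficients are analytic in $t$. Its coefficient matrix and its augmented matrix have their generic ranks outside a finite set, so these generic ranks coincide. Cramer's rule now gives a solution whose denominator is a minor $D\not\equiv0$. \qed

\subsection{Proof of Proposition \ref{prop_diff}: differentiation}
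Let $\epsilon$ be a negligible number that is at least $\eta$, $\eta_U$, and all the errors in the given relations. Choose a dyadic $r$ with $\epsilon\leq r^{10}\leq2^{10}\epsilon$, and put
\[
K:=\exp\big((\log\tfrac1r)^{1/(2C_0)}\big).
\]
Then $r$ is negligible, $\log(1/r)$ is moderate, $K$ is huge, and $K=r^{-o(1)}$. Choose a huge $B$ with $\log B=(\log K)^{o(1)}$.

\subsubsection{The size of the oscillation at scale $r$}
We find $\beta\geq Kr$ and a substantial set $E_1\subseteq E'$ on which $U$ is $(r,\beta)$-flat, such that
\begin{equation}\label{eq_stop}
\beta=Kr,\quad\text{or}\quad U\text{ is not }(r,\beta/K^2)\text{-flat on any subset of }E_1\text{ of measure at least }1/B.
\end{equation}
Let $M_0\geq1$ be a moderate bound for $U$ on $E'$, and put $b_k=M_0K^{-k}$. Start with $F_0=E'$. From $F_k$, remove $(r,b_{k+1})$-flat subsets of measure at least $1/B$ for as long as possible, and let $F_{k+1}$ be their union. Stop at the first $k$ with $b_k\leq r$. The number of steps is moderate. So either the last $F_k$ is substantial, or an earlier $F_k\setminus F_{k+1}$ is.

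On $F_k$, the values over each cube of side $r$ are covered by $B$ balls of radius $b_k$. Apply Lemma \ref{lem_jump} to the substantial set just found, with $s=r$ and radius $CM_0\max(b_k,r)$. The total loss is less than $K$ by the choice of $B$. This gives \eqref{eq_stop} with $\beta=K\max(b_k,r)$.

Put $\beta_0:=\beta/K^3\geq r^2$. By regularity with $T=r^{-3}$, we may shrink $E_1$ so that $U$ is also $(r_1,\beta_0)$-flat on it, for some dyadic $r_1\leq r^2$ with $\log(1/r_1)$ moderate. Choose functions $\widetilde U_j$ that are constant on dyadic cubes of side $r_1$, have moderate size, have components in $\beta_0\Z$, and satisfy $\widetilde U_j(z_j)=U_j(z_j)+O(\beta_0)$ on $E_1$. For a dyadic cube $Q$ of side $r$, we regard the graph of $\widetilde U_j$ over $Q$ as a set $\Gamma_{j,Q}$ of $\nu:=(r/r_1)^n$ lattice points. Positions are measured in units of $r_1$, and values in units of $\beta_0$.

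\subsubsection{Additive structure of the graphs}
For a substantial proportion of $g\in[-r,r]^n$, there is a substantial set of $w$ such that $w,w+g\in E_1$ and each $z_j$ stays in its cube of side $r$. On this set $\Delta_gU/\beta$ is a field. By regularity with $T=K^4$, the tuple $\Delta_gU$ is $(r,\beta_0)$-flat on a substantial subset. Take pairs in this subset once more. We find a substantial proportion of $(w,g,g')$ for which the four points $w$, $w+g$, $w+g'$, $w+g+g'$ lie in $E_1$ and, for every $j$, give four points of one graph $\Gamma_{j,Q}$ with
\begin{equation}\label{eq_quad}
y_1-y_2-y_3+y_4=O(1).
\end{equation}

Let $\delta_1$ be substantial, but sufficiently small compared with this proportion. Use Lemma \ref{lem_gap} repeatedly to remove pieces from each $\Gamma_{j,Q}$, until the remainder has fewer than $\delta_1\nu^3$ additive quadruples. There are moderately many pieces. By H\"older's inequality on the Fourier side, \eqref{eq_quad} has $O(\delta_1^{1/4}\nu^3)$ solutions with $y_1$ in the remainder. Hence a substantial set of $w\in E_1$ has all $n$ of its graph points in pieces.

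Select one piece for each $(j,Q)$, independently at random. We obtain a substantial set $E_2\subseteq E_1$ whose graph points over $(j,Q)$ lie in a single progression
\[
\{y_0+(\pi y,\psi y):y\in\cB\cap\Z^d\},\qquad d\leq L^C,\quad\#(\cB\cap\Z^d)\leq M\nu .
\]
Here $\cB$ is a symmetric box and the parametrization is injective. The linear maps $\pi$ and $\psi$ give the position and the value, expressed again in the original units. All these data depend on $(j,Q)$.

\subsubsection{Selection of a range of scales}
Let $K_1$ be a moderate power of two, to be chosen below. For dyadic $s\in[r_1,r]$, set
\[
S_{j,Q}(s):=\{y\in K_1^{-1}\cB\cap\Z^d:|\pi y|_\infty\leq s\},\qquad\omega_{j,Q}(s):=\max_{y\in S_{j,Q}(s)}|\psi y| .
\]
For $w\in E_2$, let $Q_j$ be the cube of side $r$ containing $z_j$, and define
\[
\Omega_w(r_1):=\beta_0+r_1,\qquad\Omega_w(s):=\beta_0+s+\max_j\omega_{j,Q_j}(s)\quad(s>r_1).
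\]
Cut each $\cB$ into $(2K_1)^d$ congruent \emph{small boxes}. If two graph points have parameters in the same small box and lie over the same dyadic cube of side $s$, the difference of their parameters belongs to $S_{j,Q}(s)$. By random selection, any substantial subset of $E_2$ has a substantial subset that uses only one small box for each $(j,Q)$.

We claim that $\Omega_w(r)\geq cK\beta_0$ outside a negligible set. If $\beta=Kr$, this is immediate. Otherwise, suppose that the inequality fails on a substantial set. Selecting small boxes then produces a substantial set on which $U$ is $(r,\beta/K^2)$-flat, contrary to \eqref{eq_stop}.

As $s$ increases, the linear span of each $S_{j,Q_j}(s)$ changes at most $L^C$ times. Split the dyadic scales from $r_1$ to $r$ at these changes and at the first step. Since $\Omega_w(r_1)\leq2\beta_0$, there are $s'<s$ with $\Omega_w(s)/\Omega_w(s')\geq K^{1/L^C}$ for which one of the following holds:
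\begin{enumerate}
\item[(a)] $s=2s'$;
\item[(b)] $s'>r_1$, and $S_{j,Q_j}(s')$ and $S_{j,Q_j}(s)$ have the same span for every $j$.
\end{enumerate}
By the pigeonhole principle, there is a set $E_3\subseteq E_2$ on which the alternative, the scales $s'$ and $s$, and an index $j_0$ attaining the maximum in $\Omega_w(s)$ are constant. We also arrange that $\Omega_w(s')$ and $\Omega_w(s)$ are within a factor of $2$ of constants $\Omega'$ and $\Omega$. The ratio $\Omega/\Omega'$ is huge. Moreover, $|E_3|\geq\delta_3$, where $\delta_3$ is substantial and independent of $K_1$.

\subsubsection{Exclusion of alternative (a)}
Over each cube of side $s'$, the values of $U_j$ on $E_3$ are covered by $(2K_1)^d$ balls of radius $O(\Omega')$. If $s'=r_1$, one ball suffices. Apply Lemma \ref{lem_jump} with the scales $s'$ and $2K_1s'$ and with radius $CM_0K_1\Omega'$. It shows that $U$ is $(2K_1s',M\Omega')$-flat on a set $E_4\subseteq E_3$ with $|E_4|\gtrsim\delta_3^C$.

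Let $Q$ be a cube of side $r$ met by $z_{j_0}(E_4)$, and let $Y\subseteq\cB\cap\Z^d$ be the set of parameters that occur there. Since $\beta_0+s=O(\Omega')$, there is $y\in S_{j_0,Q}(2s')$ with $|\psi y|\gtrsim\Omega$. Consider an arithmetic progression with step $y$ and length $K_1$. Its positions meet at most $3^n$ dyadic cubes of side $2K_1s'$. Since $\Omega/\Omega'$ is huge, flatness allows at most one of its points in $Y$ over each of these cubes.

Thus the sets $Y+ly$, $0\leq l<K_1$, have overlap at most $3^n$. They are contained in $2\cB$, and therefore
\[
K_1\,\#Y\leq3^n2^d\,\#(\cB\cap\Z^d).
\]
Summing over $Q$ gives $|E_4|\leq M_1/K_1$, where $M_1$ is moderate and independent of $K_1$. We choose $K_1$ so large that this contradicts $|E_4|\gtrsim\delta_3^C$. Hence (b) holds.

\subsubsection{The slopes}
Apply Lemma \ref{lem_slope} to $K_1^{-1}\cB$ at the scale $s'$. For each $(j,Q)$ met by $E_3$, we obtain a linear map $p_{j,Q}$ with $|p_{j,Q}|\leq M\Omega'/s'$ such that, by (b),
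\begin{equation}\label{eq_slope0}
|\psi y-p_{j,Q}\pi y|\leq M\Omega',\qquad y\in S_{j,Q}(s).
\end{equation}
Write $p_j=p_{j,Q_j}$. Pass to a substantial subset of $E_3$ that uses one small box for each $(j,Q)$. Cut $X$ into $O(s^{-n-1})$ cells, according to the dyadic interval of length $s$ containing $t$ and the dyadic cubes of side $s$ containing the points $z_j$. After discarding the cells in which our subset is sparse, we have a substantial set $E_5$ that fills a measure at least $s^{n+1}/M$ in every cell that it meets. If $w,w'\in E_5$ lie in the same cell, then \eqref{eq_slope0} and $r_1\leq s'$ give
\begin{equation}\label{eq_slope}
U_j(z_j(w'))-U_j(z_j(w))=p_j\big(z_j(w')-z_j(w)\big)+O(M\Omega').
\end{equation}
The left-hand side is $O(\Omega)$. For fixed $w$, the increment $z_j(w')-z_j(w)$ ranges over a substantial proportion of $[-s,s]^n$. Hence $|p_j|\leq M\Omega/s$ on $E_5$.

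If $\Omega/s$ is moderate, put $\theta=1$ and $\Theta=s$. If it is huge, put $\theta=0$ and $\Theta=\Omega$. In the latter case $\omega_{j_0,Q_{j_0}}(s)\gtrsim\Omega$, so \eqref{eq_slope0} gives $|p_{j_0}|\gtrsim\Omega/s$. The quantities
\[
U_j^a:=(s/\Theta)\,p_je_a
\]
are therefore moderate, and their maximum is substantial when $\theta=0$.

Take one of the given relations, and subtract its values at $w$ and at $w'=(x+h,t+\sigma)$. By \eqref{eq_slope} and Taylor's formula,
\[
\frac1\Theta\sum_j\Big(A_j(t)\,p_j\big(h+\sigma\gamma_j'(t)e_j\big)+\sigma A_j'(t)U_j(z_j)\Big)=O\Big(\frac{M\Omega'}{\Omega}+Ms\Big)\approx0 .
\]
For fixed $w$, the left-hand side is a linear form in $(h,\sigma)/s$. It is negligible on a substantial subset of a bounded cube, so its coefficients are negligible. This is \eqref{eq_diff}.

It remains to realize the $U^a$ as fields. By H\"older's inequality, a substantial proportion of the tuples $(w,g_1,\dots,g_n)$ with $g_a\in[-s,s]^n$ have $w$ and all $w+g_a$ in $E_5$ and in one cell. Fix $g_1,\dots,g_n$ such that $s^{-n}\det(g_1,\dots,g_n)$ is substantial and the corresponding set $E''$ of points $w$ is substantial. By \eqref{eq_slope}, each $U^a$ agrees on $E''$, up to a negligible error, with a linear combination of $\Delta_{g_1}U,\dots,\Delta_{g_n}U$ whose coefficients are constants of size at most $M/\beta_0$. Since $M\eta_U/\beta_0\leq Mr^8$ is negligible, this combination is a field. \qed

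\section{Smoothing inequalities on Euclidean space}

Dilating $x$ preserves resonance and non-resonance, so we may assume $|\gamma|\leq1/10$. If $x$ is restricted to a cube of side $1/4$, the functions in \eqref{eq_A} can then be replaced by periodic ones. In particular, Theorem \ref{thm_sublevel} follows from $\sR([n])$.

\subsection{Proof of Theorem \ref{thm_main}: sufficiency}
For a small dyadic $r$, consider the form
\[
\mathcal T(f_0,\dots,f_n):=\int f_0\,\cA_{\gamma,\rho}(f_1,\dots,f_m-\E_m^rf_m,\dots,f_n),
\]
where $\|\rho\|_{BV}=1$ and $f_0$ is supported in a cube of side $1/4$. Only the values of the $f_j$ on the concentric unit cube matter. The weight $\rho$ is a superposition of indicators of intervals, so $\sS(\{0,\dots,n\})$ gives
\begin{equation}\label{eq_Linfty}
|\mathcal T(f_0,\dots,f_n)|\lesssim\exp\big(-(\log\tfrac1r)^c\big)\prod_{j=0}^n\|f_j\|_\infty .
\end{equation}
We interpolate this with two bounds that are uniform in $r$. The first is H\"older's inequality, for any exponents with $\sum_{j=0}^n1/q_j=1$. The second is
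\begin{equation}\label{eq_improving}
|\mathcal T(f_0,\dots,f_n)|\lesssim\|f_0\|_\infty\prod_{j=1}^n\|f_j\|_{q_*}\qquad\text{for some }1<q_*<n .
\end{equation}

To prove \eqref{eq_improving}, we may omit $\E_m^r$ and take absolute values. For $i\neq j$, the plane curve $(\gamma_i,-\gamma_j)$ is not contained in a line. By van der Corput's lemma its measure has power Fourier decay, so convolution with it maps $L^q(\R^2)$ to $L^{q'}(\R^2)$ for some $q<2$. This bounds the form when $f_i$ and $f_j$ are measured in $L^q$ in the variables $x_i,x_j$ and in $L^2$ in the others, and the remaining functions are bounded. By Minkowski's inequality, the mixed norms may be taken in a fixed order of the variables. Interpolate these bounds with equal weights over all pairs $\{i,j\}$. Every $f_j$, $j\geq1$, then has an exponent smaller than $n$ in every variable. On the unit cube, this gives \eqref{eq_improving}.

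The point $(1/p',1/p_1,\dots,1/p_n)$ is a convex combination of the origin, the point $(0,1/q_*,\dots,1/q_*)$, and a H\"older point, with a positive weight on the origin. So \eqref{eq_Linfty} holds for these exponents, with a smaller $c$. H\"older's inequality allows us to sum over the cubes.

Finally, the operator $\E_m^r(1-P_{\lambda/2})$ has norm $O(1)$ on $L^1$ and norm $O((r\lambda)^{-1})$ on $L^\infty$. If $f_m$ is as in \eqref{eq_smoothing} and $r$ is comparable to $\lambda^{-1/2}$, then $\|\E_m^rf_m\|_{p_m}\lesssim\lambda^{-c}\|f_m\|_{p_m}$. This proves part (1). \qed

\subsection{Proof of Theorem \ref{thm_main}: necessity}
The construction extends the one in \cite{HL}. Assume \eqref{eq_res}, normalized so that $c_m=1$ for some $m$. Define
\[
\phi_j(x):=\begin{cases}\operatorname{Re}\big(c_jA_j^{-1}e^{A\cdot x}\big),&A_j\neq0,\\ \operatorname{Re}\big(c_jx_je^{A\cdot x}\big),&A_j=0.\end{cases}
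\]
In both cases $\partial_j\phi_j=\operatorname{Re}(c_je^{A\cdot x})$. Hence
\[
\partial_t\sum_j\phi_j(x+\gamma_j(t)e_j)=\operatorname{Re}\Big(e^{A\cdot x}\sum_jc_j\gamma_j'e^{A_j\gamma_j}\Big)=0 .
\]
Let $f_j=e(N\phi_j)\1_{[-2,2]^n}$. Then $|\cA_{\gamma,\rho}(f_1,\dots,f_n)|=|\int\rho|$ on $[0,1]^n$ for every $N$. Since $\partial_m\phi_m\neq0$ almost everywhere, the Riemann--Lebesgue lemma and dominated convergence give $P_\lambda f_m\to0$ in $L^{p_m}$ as $N\to\infty$, for each fixed $\lambda$. Replacing $f_m$ by $f_m-P_\lambda f_m$, we conclude that $\varepsilon_{\gamma,\rho}(\lambda)\gtrsim|\int\rho|$ for all $\lambda$. \qed

\subsection{Proof of Corollary \ref{cor_alg}}
A curve in a hyperplane is resonant with $A=0$. Conversely, suppose that $1,\gamma_1,\dots,\gamma_n$ are linearly independent. Exponentials of algebraic functions with pairwise non-constant differences are linearly independent over the field of algebraic functions. Indeed, normalizing and differentiating a shortest dependence would show that $e^g$ is algebraic for a non-constant algebraic $g$, which is impossible near a pole of $g$. Apply this to $0$ and the functions $A_j\gamma_j$ with $A_j\neq0$. It follows from \eqref{eq_res} that $c_j=0$ whenever $A_j\neq0$. What remains is a linear relation among the $\gamma_j'$, so $c=0$. \qed

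\section{Applications}

\subsection{Maximal operator: proof of Theorem \ref{thm_max}}
Let $R_l=P_{2^l}-P_{2^{l-1}}$, and decompose $f_j=P_{2^{-k}}f_j+\sum_{l\geq1}R_{l-k}f_j$ at the scale $2^k$. Consider the terms in which the indices $j\in J$ carry $R_{l_j-k}$ and the others carry $P_{2^{-k}}$. The product of the latter factors, and also its $t$-derivative, is $O(\prod_{j\notin J}\mathcal M_jf_j(x))$. Here $\mathcal M_j$ is the Hardy--Littlewood maximal operator in $x_j$. This settles the case $J=\varnothing$. Otherwise, integration by parts in $t$ reduces the problem to estimating
\[
\sup_k\big|\cA_{2^k(\gamma_j)_{j\in J},\,\rho\1_{I'}}\big((R_{l_j-k}f_j)_{j\in J}\big)\big|\quad\text{in }L^q,\qquad\frac1q=\sum_{j\in J}\frac1{p_j},
\]
uniformly over intervals $I'\subseteq I$.

Bound the supremum by the $\ell^q$ norm, rescale, and apply Theorem \ref{thm_main} in the variables $(x_j)_{j\in J}$. For $|J|=1$, use van der Corput's lemma and interpolation instead. By H\"older's inequality, the result is at most a constant times
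\[
\exp\big(-(\max_jl_j)^c\big)\prod_{j\in J}\Big(\sum_k\|R_kf_j\|_{p_j}^{p_j}\Big)^{1/p_j}\lesssim\exp\big(-(\max_jl_j)^c\big)\prod_{j\in J}\|f_j\|_{p_j},
\]
because $p_j\geq2$. This is summable in $(l_j)_{j\in J}$. \qed

\subsection{Ergodic averages: proof of Theorem \ref{thm_erg}}
Let $f_j^\tau:=\avg_{0\leq\sigma\leq\tau}f_j\circ T_j^\sigma$. The averages of $f_j-f_j^{\sqrt s}$ over $T_j$-orbit segments of length about $s^{3/4}$ are $O(s^{-1/4})$. Apply \eqref{eq_Linfty}, with $r$ comparable to $s^{-1/4}$, along the orbits $x\mapsto T_1^{sx_1}\cdots T_n^{sx_n}y$, and integrate in $y$. It follows that replacing every $f_j$ by $f_j^{\sqrt s}$ changes the average by $O(\exp(-(\log s)^c))$ in $L^1(Y)$. These errors are summable along $(s_k)$.

It remains to treat the average of the functions $f_j^{\sqrt s}$. By Birkhoff's theorem, $g_{j,N}:=\sup_{\tau\geq N}|f_j^\tau-f_j^*|$ decreases to $0$ almost everywhere. The distribution of $\gamma_j(t)$ is absolutely continuous. Approximating its density by step functions and using Birkhoff's theorem again, we get
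\[
\limsup_{s\to\infty}\ \avg_{t\in I}\,\big|f_j^{\sqrt s}-f_j^*\big|\big(T_j^{s\gamma_j(t)}y\big)\leq g_{j,N}^*(y)
\]
for almost every $y$. Here $g_{j,N}^*$ is the $T_j$-invariant projection of $g_{j,N}$, which tends to $0$ almost everywhere as $N\to\infty$. Both conclusions follow. \qed

\subsection{Corner-type pattern: proof of Theorem \ref{thm_pattern}}
We use Bourgain's pigeonholing over scales \cite{Bou}, with entropy in place of energy. This needs only $O(\log(2/|E|))$ scales, which compensates for the lack of a power gain.

After a dilation, we may assume that $E\subseteq[0,1/4]^n$, $|\gamma|\leq1/10$, and $I=[0,1]$, and we may work on $\T^n$. Put $\alpha=|E|$ and $m_j^r=\E_j^r\1_E$. The entropy $\mathcal H(r)=\sum_j\int m_j^r\log m_j^r$ lies in $[n\alpha\log\alpha,0]$. For dyadic $r'<r$, Pinsker's inequality gives
\[
\mathcal H(r')-\mathcal H(r)\geq\frac1{2\alpha}\sum_j\|m_j^{r'}-m_j^r\|_1^2 .
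\]
Let $\epsilon>0$ be a small constant. Starting from $r_0=1$, define $\sigma_k=\epsilon\alpha r_k$, and let $r_{k+1}$ be a dyadic number comparable to $1/\sQ(\sigma_k)$, with a large constant in $\sQ$. For some $k\lesssim\epsilon^{-2}\log(2/\alpha)$, the scales $r=r_k$ and $r'=r_{k+1}$ satisfy $\|m_j^{r'}-m_j^r\|_1\leq\epsilon\alpha$ for every $j$. Write $\sigma=\sigma_k$.

The set $F_j=\{m_j^{r'}<m_j^r/2\}$ satisfies $\int_{F_j}m_j^r\leq2\epsilon\alpha$. Let $(x,t)$ be uniform on $\T^n\times[\sigma,2\sigma]$. If $\gamma_j$ vanishes to order $d_j$ at $0$, then $\gamma_j(t)$ has a density bounded by $C/h_j$ and supported in $[-h_j,h_j]$, where $h_j=C\sigma^{d_j}\geq r'$. Therefore
\[
\mathbb P(x\in E,\ z_j\in F_j)\lesssim\int m_j^{r'}(x)\avg_{|y|\leq2h_j}\1_{F_j}(x+ye_j)\,dx\lesssim\epsilon\alpha+\int_{F_j}m_j^r+\frac{h_j}r\lesssim\epsilon\alpha .
\]
The events $\{x\in E,\ m_j^r(x)<\epsilon\alpha\}$ and $\{m_j^r(z_j)\neq m_j^r(x)\}$ also have probability $O(\epsilon\alpha)$. Hence, with probability at least $\alpha/2$, we have $x\in E$ and $m_j^{r'}(z_j)\geq\epsilon\alpha/2$ for all $j$. By $\sS(\{0,\dots,n\})$,
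\[
\int_{\T^n}\int_\sigma^{2\sigma}\prod_{j=0}^n\1_E(z_j)\,dt\,dx\geq\frac{\sigma\alpha}2\Big(\frac{\epsilon\alpha}2\Big)^n-C\exp\big(-(\log\tfrac1{r'})^c\big)>0 .
\]
So $E$ contains the pattern with $t\geq\sigma$. Finally, the recursion gives $\log\log(1/\sigma)\leq C^{k+1}\log(2/\alpha)\leq C\alpha^{-C}$. \qed

\appendix

\section{Progressions, lattice points, and analytic functions}

\begin{lemma}\label{lem_gap}
Let $\Gamma$ be a subset of a lattice with at most $\nu$ elements and at least $\delta\nu^3$ additive quadruples. There are $d\lesssim\log^6(2/\delta)$, a box $\cB=\prod_{i\leq d}[-N_i,N_i]$ with positive integers $N_i$, and a homomorphism $\phi$ from $\Z^d$ to the lattice with the following properties. The map $\phi$ is injective on $\cB\cap\Z^d$. The progression $\mathcal P=\phi(\cB\cap\Z^d)$ lies in $2\Gamma-2\Gamma$ and has $O(\delta^{-C}\nu)$ elements. Some translate of $\mathcal P$ contains at least $\nu/\sQ(\delta)$ points of $\Gamma$.
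\end{lemma}
\begin{proof}
The Balog--Szemer\'edi--Gowers theorem \cite{TV} gives $G\subseteq\Gamma$ with $\#G\gtrsim\delta^C\nu$ and $\#(G+G)\leq K\#G$, where $K\lesssim\delta^{-C}$. By Sanders' theorem \cite[Theorem 1.1]{San}, the set $2G-2G$ contains a proper symmetric progression $\mathcal P$ of dimension $O(\log^62K)$ with at least $\exp(-O(\log^72K))\#G$ elements. The Pl\"unnecke--Ruzsa inequality \cite{TV} gives $\#\mathcal P\leq K^4\#G$ and $\#(G+\mathcal P)\leq K^5\#G$. By averaging, some translate of $\mathcal P$ contains at least $\#G\,\#\mathcal P/\#(G+\mathcal P)$ points of $G$.
\end{proof}

\begin{lemma}\label{lem_slope}
Let $\mathcal K\subseteq\R^d$ be a symmetric convex body, let $\pi:\R^d\to\R^n$ and $\psi:\R^d\to\R^k$ be linear, and let $s>0$. Put $S=\{y\in\mathcal K\cap\Z^d:|\pi y|_\infty\leq s\}$, $V=\operatorname{span}S$, and $\omega=\max_S|\psi|$. There is a linear map $p:\R^n\to\R^k$ such that
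\[
|p|\leq M_d\,\omega/s,\qquad|\psi y-p\pi y|\leq M_d\,\omega\quad(y\in\mathcal K\cap V),
\]
where $M_d=C_{n,k}\,3^d(d+1)!$.
\end{lemma}
\begin{proof}
We may assume $m:=\dim V\geq1$. Normalize volume on $V$ so that $V\cap\Z^d$ has covolume $1$, and let $\mathcal C=\{y\in\mathcal K\cap V:|\pi y|_\infty\leq s\}$. Choose $b_1,\dots,b_m\in S$ whose determinant $\Delta$ has maximal absolute value. Then $S\subseteq\{\sum\theta_ib_i:|\theta_i|\leq1\}$, so $\#S\leq3^m|\Delta|$. Some translate of $\mathcal C/2$ contains at least $2^{-m}\operatorname{vol}\mathcal C$ lattice points, and their differences lie in $S$. Thus $\operatorname{vol}\mathcal C\leq6^m|\Delta|$.

Let $y=\sum\theta_ib_i\in\mathcal C$. The body $\mathcal C$ contains the convex hull of $\pm y$ and the points $\pm b_l$ with $l\neq i$, whose volume is $2^m|\theta_i\Delta|/m!$. Hence $|\theta_i|\leq3^mm!$. It follows that
\[
|\psi y|\leq3^m(m+1)!\,\omega\,\max\big(\|y\|_{\mathcal K},|\pi y|_\infty/s\big),\qquad y\in V,
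\]
where $\|\cdot\|_{\mathcal K}$ is the norm with unit ball $\mathcal K$. Embed $V$ in $V\times\R^n$ by $y\mapsto(y,\pi y)$, and extend each coordinate of $\psi$ by the Hahn--Banach theorem. The restriction of this extension to $\R^n$ is the required map $p$.
\end{proof}

\begin{lemma}\label{lem_remez}
For every finite-dimensional space of analytic functions on $I$, there are $c,C>0$ such that every nonzero element $F$ satisfies $|\{t\in I:|F(t)|\leq\epsilon\|F\|_\infty\}|\leq C\epsilon^c$ for all $\epsilon>0$.
\end{lemma}
\begin{proof}
By analyticity and compactness, there is $N$ such that $\sum_{l\leq N}|F^{(l)}(t)|\gtrsim\|F\|_\infty$ for all $F$ and $t$. Cut $I$ into boundedly many intervals, on each of which one of these derivatives is bounded below. On each interval, apply van der Corput's sublevel set estimate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} L. Becker and B. Krause, \emph{On multi-linear maximal operators along homogeneous curves}, arXiv:2508.09080.

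\bibitem{Bou} J. Bourgain, \emph{A nonlinear version of Roth's theorem for sets of positive density in the real line}, J. Analyse Math. 50 (1988).

\bibitem{Ch1} M. Christ, \emph{On trilinear oscillatory integral inequalities and related topics}, arXiv:2007.12753.

\bibitem{Ch2} M. Christ, \emph{On implicitly oscillatory quadrilinear integrals}, arXiv:2204.03780.

\bibitem{Ch3} M. Christ, \emph{A three term sublevel set inequality}, arXiv:2204.04346.

\bibitem{CDKR} M. Christ, P. Durcik, V. Kova\v{c}, and J. Roos, \emph{Pointwise convergence of certain continuous-time double ergodic averages}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem{CDR} M. Christ, P. Durcik, and J. Roos, \emph{Trilinear smoothing inequalities and a variant of the triangular Hilbert transform}, Adv. Math. 390 (2021).

\bibitem{CZ} M. Christ and Z. Zhou, \emph{A class of singular bilinear maximal functions}, J. Funct. Anal. 287 (2024).

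\bibitem{DFR} P. Durcik, M. Fraccaroli, and J. Roos, \emph{A curved three-dimensional simplex Hilbert transform}, arXiv:2610.24850.

\bibitem{GLZ} J. Guo, X. Li, and G. Zhan, \emph{Boundedness of multilinear Hilbert transforms along moment curves}, arXiv:2609.07513.

\bibitem{HL} M. Hsu and F. Y.-H. Lin, \emph{Smoothing inequalities for corner-type bilinear averages: geometric characterization and applications}, arXiv:2410.15791.

\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan, and J. Wright, \emph{The multilinear circle method and a question of Bergelson}, Ann. of Math., to appear; arXiv:2411.09478.

\bibitem{KMPW} B. Krause, M. Mirek, S. Peluse, and J. Wright, \emph{Polynomial progressions in topological fields}, Forum Math. Sigma 12 (2024).

\bibitem{PP} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).

\bibitem{San} T. Sanders, \emph{On the Bogolyubov--Ruzsa lemma}, Anal. PDE 5 (2012); arXiv:1011.0107.

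\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
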